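\documentclass[11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\title[Asymptotic irreducibility of dynatomic curves]{An asymptotic irreducibility theorem for\\ dynatomic curves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Phi_n(z,c)$ be the $n$-th dynatomic polynomial of $z^d+c$. It is irreducible over $\mathbb C$, and it is an open question whether it stays so in characteristic $p\nmid d$. We first bound the singularities of the curve of $n$-periodic points, with a power saving that is uniform in $p$. From this we deduce that, modulo every prime $p\nmid d$, the polynomial $\Phi_n$ has a geometrically irreducible factor of degree $d^n-O_d(n^4d^{9n/10})$. This answers the question up to an exponentially small proportion of the roots; we do not exclude further small factors. As an application, we obtain the same conclusion for preperiodic points with tails of arbitrary length.
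\end{abstract}

\maketitle

\section{Introduction}
Let $d\geq 2$, let $k$ be an algebraically closed field whose characteristic $p\geq 0$ does not divide $d$, and let $f=z^d+c\in k[c][z]$. We write $f^n$ for the $n$-th iterate of $f$, and we set $F_n\coloneqq f^n(z)-z$. The \emph{dynatomic polynomials} $\Phi_n\in k[z,c]$ are defined by the identities $F_n=\prod_{m\mid n}\Phi_m$. The roots of $\Phi_n$ in $\overline{k(c)}$ are the points of exact period $n$, and there are $d^n-O(d^{n/2})$ of them. The curve $\Phi_n=0$ is the dynamical counterpart of the modular curve $Y_1(n)$.

In characteristic zero $\Phi_n$ is irreducible, by work of Bousch \cite{bousch}, Lau and Schleicher \cite{LS} and Morton \cite{morton}. The corresponding result for preperiodic points is due to Gao \cite{gao}. Much less is known when $p>0$. Morton \cite{morton} attached to each $n$ a discriminant, and proved irreducibility modulo the primes $p\nmid d$ that do not divide it. This criterion was refined by Doyle, Krieger, Obus, Pries, Rubinstein-Salzedo and West \cite{DKOPRW}. Since the excluded primes depend on $n$, these results do not describe what happens in a fixed characteristic as $n$ grows. In that setting, Doyle and Poonen \cite{DP} proved that the degrees and gonalities of the components tend to infinity (see \cite{JX} for general complex families). They report in \cite[Section 2]{DP} that experiments suggest irreducibility whenever $p\nmid d$, and leave this open. We know of no result in the literature that gives, for fixed $p$ and all large $n$, even one factor of degree exponential in $n$.

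We will show that a single factor contains all but an exponentially small proportion of the roots, uniformly in $p$. Two components of the curve $F_n=0$ can only meet at singular points, so the main task is to count these. Put
$$\lambda_n\coloneqq\frac{\partial f^n}{\partial z},\qquad A_n\coloneqq \frac{\partial f^n}{\partial c}=\sum_{j=1}^n\lambda_{n-j}\circ f^j,\qquad B_n\coloneqq\sum_{j=1}^n(f^{j-1})^d\cdot(\lambda_{n-j}\circ f^j).$$
Thus $B_n$ is the derivative with respect to $u$, at $u=1$, of the $n$-th iterate of $uz^d+c$.

\begin{definition}
Let $I_n\coloneqq(F_n,\lambda_n-1,A_n,B_n)\subseteq k[z,c]$. The \emph{singular length} of $F_n$ is $\tau_n\coloneqq\dim_k k[z,c]/I_n$.
\end{definition}

Euler's identity gives
\begin{equation}\label{euler}
(d-1)B_n=z(\lambda_n-1)+cA_n-F_n.
\end{equation}
Hence $\tau_n$ is the total Tjurina number of the affine curve $F_n=0$ when $p\nmid d-1$. When $p\mid d-1$ the parameter $c$ is inseparable, since $f$ is conjugate to $c^{d-1}z^d+1$. In that case every point of the curve with $c\neq0$ and $\lambda_n=1$ is singular, and the generator $B_n$ compensates for this.

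The ideal $(F_n,\lambda_n-1)$ has codimension $n(d-1)d^{n-1}$. Our first result improves on this trivial bound for $\tau_n$ by a power of the degree.

\begin{theorem}\label{thm:sing}
There is a constant $C$, depending only on $d$, such that $\tau_n\leq Cn^4d^{9n/10}$ for every $n\geq1$.
\end{theorem}

The proof uses an auxiliary polynomial in the spirit of Stepanov's method \cite{stepanov}. Write $n=m+r$. At a point of the scheme defined by $I_n$, the first derivatives of $f^m$ agree with those of a branch of $f^{-r}$. The branches of $f^{-r}$ satisfy a partial differential equation of degree about $d^{r/3}$, while $f^m$ satisfies none of degree much below $d^{m/7}$. This produces one small non-zero element of $I_n$. A single element turns out to be enough, because $I_n$ is invariant under $f$.

Comparing Theorem \ref{thm:sing} with a computation at $c=\infty$, we obtain our main result.

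\begin{theorem}\label{thm:giant}
There are constants $n_0$ and $C$, depending only on $d$, such that for every $n\geq n_0$ the polynomial $\Phi_n$ has an irreducible factor $\Psi_n\in k[z,c]$, monic in $z$, with
$$\deg_z\Psi_n\geq d^n-Cn^4d^{9n/10}.$$
\end{theorem}

The hypothesis $p\nmid d$ cannot be dropped: if $d=p$, then $F_n=\sum_{j<n}(z^p-z+c)^{p^j}$, and all its irreducible factors have degree $p$. We stress that Theorem \ref{thm:giant} falls short of the expected equality $\Psi_n=\Phi_n$. A component of small degree creates too few singular points to be detected by Theorem \ref{thm:sing}. The component that we find does carry almost all of the genus.

\begin{corollary}\label{cor:genus}
If $p\nmid d(d-1)$ and $n\geq n_0$, the curve $\Psi_n=0$ has geometric genus
$$\tfrac12\big((d-1)n-d-1\big)d^{n-1}+O(n^5d^{9n/10}).$$
In particular, this genus is asymptotic to that of the curve $\Phi_n=0$ over $\mathbb C$, uniformly in $p$.
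\end{corollary}

Finally, we turn to preperiodic points. Those that enter an $n$-cycle after exactly $m+1$ steps are the roots of the polynomials $\Phi_n(\zeta f^m(z),c)$, where $\zeta^d=1$ and $\zeta\neq1$ (see \cite[Section 2]{DP}). Theorem \ref{thm:giant} extends to all of them.

\begin{theorem}\label{thm:preper}
There is a constant $n_1\geq n_0$, depending only on $d$, such that $\Psi_n(\zeta f^m(z),c)$ is irreducible in $k[z,c]$ for all $n\geq n_1$, all $m\geq0$ and all $d$-th roots of unity $\zeta\neq1$.
\end{theorem}

The paper is organized as follows. Section \ref{sec:bound} contains the proof of Theorem \ref{thm:sing}. In Section \ref{sec:factor} we deduce Theorem \ref{thm:giant} and Corollary \ref{cor:genus}, and in Section \ref{sec:preper} we prove Theorem \ref{thm:preper}.

\subsection*{Notation and conventions}
Constants implied by $\ll$ and $O$ depend only on $d$, and never on $k$. Dimensions are taken over $k$. For $P\in k[c][z]$, we write $\deg P$ for the degree in $z$ and $P\circ f$ for $P(f(z),c)$. We call $P$ \emph{primitive} if its coefficients have no common factor in $k[c]$. The degree of a rational function in one variable is its degree as a map.

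If $P,P'$ are coprime and of positive degree, then $\dim k[z,c]/(P,P')\leq\deg_c\Res_z(P,P')$, with equality when $P$ is monic. We will often use the chain rule in the form
\begin{equation}\label{chain}
\begin{gathered}
\lambda_{m+r}=(\lambda_r\circ f^m)\lambda_m,\\
A_{m+r}=A_r\circ f^m+(\lambda_r\circ f^m)A_m,\qquad B_{m+r}=B_r\circ f^m+(\lambda_r\circ f^m)B_m.
\end{gathered}
\end{equation}

\section{Bounding \texorpdfstring{$\tau_n$}{the singular length}}\label{sec:bound}

Theorem \ref{thm:sing} rests on two independent ingredients. The first is a bound for the codimension of an invariant ideal in terms of a single polynomial (Proposition \ref{prop:ideal}). The second is a non-vanishing statement (Propositions \ref{prop:nonspecial} and \ref{prop:special}).

\subsection{The place at infinity.}\label{sec:infinity}
We begin with the symbolic dynamics at $c=\infty$, as in \cite[Lemma 1]{morton} and \cite[Lemma 4.2]{DP}. Let $\Omega$ be an algebraic closure of $k((1/c))$. Let $\delta$ be the negative of its valuation, normalized by $\delta(c)=d$, and fix $s\in\Omega$ with $s^d=-c$.

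If $\delta(x)>1$ then $\delta(f(x))=d\delta(x)$, and if $\delta(x)<1$ then $\delta(f(x))=d$. Hence the function $g(x)\coloneqq\lim_j d^{-j}\max\{\delta(f^j(x)),1\}$ satisfies
\begin{equation}\label{green}
\delta(f^j(x))\leq\max\{1,d^jg(x)\},\quad\text{with equality if $g(x)=0$ or $d^jg(x)>1$}.
\end{equation}
Put $\cK_j\coloneqq\{x\colon\delta(f^j(x))\leq1\}=\{x\colon g(x)\leq d^{-j}\}$.

The inverse branches $y\mapsto\zeta s(1-y/c)^{1/d}$, with $\zeta^d=1$, map the disc $\cK_0$ onto $d$ disjoint subdiscs, and they lower $\delta(y-y')$ by exactly $d-1$. Therefore $\cK_j$ is a disjoint union of $d^j$ discs of the form $\delta(x-x_0)\leq r_j$, where $r_j\coloneqq1-(d-1)j$. We call these the \emph{discs of level $j$}. Each of them contains $d$ discs of level $j+1$, and points $x,y$ in two different ones satisfy $\delta(x-y)=r_j$.

For $j\geq1$, each disc of level $j$ contains exactly one root of $f^j$ and, by the contraction principle, exactly one root of $F_j$. In particular $F_j$ is separable. Its roots lie in $s\,k[[s^{1-d}]]$, because the inverse branches preserve this complete set.

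For an integer $i=\sum_j b_jd^j$ with $0\leq b_j<d$, put $|i|\coloneqq\sum_j b_j$ and $M_i\coloneqq\prod_j(f^j)^{b_j}$. As $M_i$ is monic of degree $i$, these polynomials form a $k[c]$-basis of $k[c][z]$ (compare \cite{bousch,benedetto}). The \emph{weight} of $P=\sum_i p_iM_i$ is
$$w(P)\coloneqq\max_i\{\delta(p_i)+|i|\}.$$
Repeated use of $(f^j)^d=f^{j+1}-c$ shows that $c^a\prod_j(f^j)^{b_j}$ has weight at most $da+\sum_j b_j$, for arbitrary $b_j\geq0$. It follows that
$$w(PP')\leq w(P)+w(P'),\qquad w(P\circ f)\leq w(P),\qquad w(\lambda_m),\,w(B_m)\leq dm.$$
Moreover, \eqref{green} gives
\begin{equation}\label{bernstein}
\delta(P(x))\leq w(P)+g(x)\deg P\qquad\text{for all }x\in\Omega.
\end{equation}

Let $\widehat h\geq0$ be the canonical height of $f$ on $\overline{k(c)}$ \cite{CS}, normalized so that the Weil height of $c$ is $d$. It satisfies $\widehat h(f(x))=d\widehat h(x)$. Let $Q$ be primitive, with leading coefficient $a$ and distinct roots $x$ of multiplicities $\mu(x)$. Since $f$ has good reduction at the finite places, Gauss's lemma gives
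$$h(Q)\coloneqq\delta(a)+\sum_x\mu(x)g(x)=\sum_x\mu(x)\widehat h(x).$$

The second part of the next lemma is analogous to the known bounds for multiple roots of complex polynomials with small coefficients \cite{BEK}.

\begin{lemma}\label{lem:mult}
Let $Q$ be primitive, of degree $N\geq1$ and weight $w$. Then $h(Q)\leq w$ and $\sum_x\mu(x)^2\leq4d^2Nw(1+\log N)$.
\end{lemma}
\begin{proof}
Fix $j\geq0$. Let $\cD$ be a disc of level $j+1$, let $N_\cD$ be the number of roots of $Q$ in $\cD$, counted with multiplicity, and let $\cD_0\supseteq\cD$ be the disc of level $j$. Since $k$ is infinite, there is $y_0\in\cD_0$ with $\delta(y_0-x)=r_j$ for every root $x\in\cD_0$. For $y\in\cD$ and any root $x$ we have $\delta(y-x)\leq\delta(y_0-x)$, and the difference is at least $1$ if $x\in\cD$. So \eqref{bernstein}, applied at $y_0$, gives
$$\delta(Q(y))\leq w+Nd^{-j}-N_\cD.$$

Now let $l>j$ and let $y$ run over the roots of $f^l$. These are equally distributed among the discs of level $j+1$, and they also satisfy $\delta(Q(y))\leq w+Nd^{-l}$. The average of $\delta(Q(y))$ is $\delta(a)+d^{-l}\sum_x\mu(x)\delta(f^l(x))$, which tends to $h(Q)$ as $l\to\infty$ by \eqref{green}. Therefore
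\begin{equation}\label{average}
h(Q)+d^{-j-1}\sum_{\cD}\max\{N_\cD-Nd^{-j},0\}\leq w.
\end{equation}
In particular $h(Q)\leq w$.

Given $1\leq t\leq N$, take $j$ minimal with $d^j\geq2N/t$. A disc $\cD$ that contains a root with $\mu(x)\geq t$ has $N_\cD-Nd^{-j}\geq N_\cD/2$. A root outside $\cK_{j+1}$ contributes at least $\mu(x)d^{-j-1}$ to $h(Q)$. Hence \eqref{average} gives
$$\sum_{\mu(x)\geq t}\mu(x)\leq2d^{j+1}w\leq 4d^2Nw/t.$$
Summing over $t=1,\ldots,N$ proves the second claim.
\end{proof}

A divisor of $Q$ may have larger weight than $Q$. We can still bound intersections between divisors, by a confluent version of the determinant estimates of Baker \cite{baker} and Benedetto \cite{benedetto}.

\begin{lemma}\label{lem:bezout}
Let $Q$ be as in Lemma \ref{lem:mult}, and let $P,P'$ be coprime divisors of $Q$ in $k[z,c]$. Then $\dim k[z,c]/(P,P')\ll Nw(\log2N)^2$.
\end{lemma}
\begin{proof}
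The polynomials $P,P'$ are primitive, so we may assume that both have positive degree. Put
$$\Delta\coloneqq a^{2N}\prod_{x\neq y}(x-y)^{\mu(x)\mu(y)},$$
where $(x,y)$ runs over the ordered pairs of distinct roots of $Q$. This element is purely inseparable over $k(c)$.

Let $|\cdot|$ be an absolute value on $\overline{k(c)}$ above a finite place, and let $[x,y]\leq1$ be the chordal distance $|x-y|/(\max\{1,|x|\}\max\{1,|y|\})$. Gauss's lemma, applied to $Q$, $P$ and $P'$, gives
$$|\Delta|\leq\prod_{x\neq y}[x,y]^{\mu(x)\mu(y)}\leq|\Res_z(P,P')|.$$
So some positive power of $\Delta/\Res_z(P,P')$ is a non-zero element of $k[c]$, and $\delta(\Res_z(P,P'))\leq\delta(\Delta)$.

Consider the matrix with rows indexed by the pairs $(x,b)$ with $0\leq b<\mu(x)$, and columns indexed by $0\leq i<N$, whose entry is the coefficient of $t^b$ in $M_i(x+t)$. Let $V$ be its determinant. The confluent Vandermonde formula, which in this form holds in every characteristic, gives $\Delta=\pm a^{2N}V^2$.

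Put $L\coloneqq\lceil\log_d2N\rceil$, and extend $\delta$ to $\Omega[t]$ as the Gauss norm with $\delta(t)=-(d-1)L$. Induction on $j$, using \eqref{green}, shows that
$$\delta(f^j(x+t)-f^j(x))\leq(d-1)(j-L)+(d^j-1)g(x)\qquad(0\leq j\leq L).$$
Hence $\delta(f^j(x+t))\leq1+d^jg(x)$, and $\delta(M_i(x+t))\leq(d-1)L+Ng(x)$ for $i<N$. The entries in row $(x,b)$ therefore have $\delta\leq(d-1)L(b+1)+Ng(x)$. Summing over the rows, we get
$$\delta(\Delta)\leq2Nh(Q)+2dL\sum_x\mu(x)^2,$$
and Lemma \ref{lem:mult} finishes the proof.
\end{proof}

\subsection{Invariant ideals.}

\begin{proposition}\label{prop:ideal}
Let $I\subseteq k[z,c]$ be an ideal that contains $F_n$ and $\lambda_n-1$ and is stable under $P\mapsto P\circ f$. Put $\cA\coloneqq k[z,c]/I$. If $Q$ is primitive, of degree $N\geq1$ and weight $w$, then
$$\dim\cA\ll n\dim(Q\cA)+nNw(\log2N)^2.$$
\end{proposition}
\begin{proof}
Since $F_n$ is separable, it is coprime to $\lambda_n-1$, and $\cA$ has finite dimension. Since $F_n\in I$, composition with $f$ induces an automorphism of $\cA$, of order dividing $n$.

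Define $Q_0\coloneqq Q$ and $Q_{j+1}\coloneqq\gcd(Q,Q_j\circ f)$. Then $P\coloneqq Q/Q_{j+1}$ and $P'\coloneqq(Q_j\circ f)/Q_{j+1}$ are coprime. Both divide $Q\cdot(Q\circ f)$, which is primitive, of degree $(d+1)N$ and of weight at most $2w$. They also annihilate the cyclic module $Q_{j+1}\cA/(Q,Q_j\circ f)\cA$. By Lemma \ref{lem:bezout},
$$\dim Q_{j+1}\cA\leq\dim Q\cA+\dim Q_j\cA+O(Nw(\log2N)^2).$$
Thus $\dim Q_n\cA$ satisfies the required bound, and it remains to estimate $\dim\cA/Q_n\cA$.

If $x$ is a root of $Q_n$, then $f^n(x)$ is a root of $Q$, so $\widehat h(x)\leq d^{-n}h(Q)\leq d^{-n}w$. Hence every irreducible factor $\Gamma$ of $Q_n$ has $h(\Gamma)\leq d^{-n}w\deg\Gamma$. Choose $R\in\{F_n,\lambda_n-1\}$ coprime to $\Gamma$. By \eqref{bernstein},
$$\dim\cA/\Gamma\cA\leq\delta(\Res_z(\Gamma,R))\leq h(\Gamma)\deg R+w(R)\deg\Gamma\leq(w+dn)\deg\Gamma.$$
Summing over the factors of $Q_n$, with multiplicity, gives $\dim\cA/Q_n\cA\leq N(w+dn)$. This is $O(nNw)$, because $w\geq1$.
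\end{proof}

\subsection{Relations between an iterate and its derivatives.}
In this subsection only, we specialize $c$ to an element $c_0\in k$, so that $f,\lambda_m,A_m,B_m\in k[z]$. We call $c_0$ \emph{special} if $c_0=0$, or if $d=2$ and $c_0=-2$. A \emph{relation} for a tuple of elements of $k(z)$ is a non-zero polynomial over $k$ that vanishes at the tuple, and its degree is its total degree. We let $\kappa$ be an algebraic closure of $k(X)$, where $X$ is an indeterminate.

\begin{lemma}\label{lem:differential}
Suppose that $c_0$ is not special. Let $\rho\in\kappa(z)^\times$, let $b\neq0$ be an integer and let $l\geq4$. Then $\rho_l\coloneqq(\rho\circ f^l)\lambda_l^b$ has degree at least $d^{l-4}$.
\end{lemma}
\begin{proof}
Define $\rho_j$ by the same formula for all $j\geq 0$. Since $f$ is tamely ramified,
$$\ord_y\rho_{i+j}+b=\mult_y(f^j)\cdot(\ord_{f^j(y)}\rho_i+b).$$
Fix a $d$-th root of unity $\zeta\neq1$ and a point $y_1\neq c_0$ with $f(y_1)=\zeta c_0$. The points $0$ and $y_1$ have the same image under $f^2$, with multiplicities $d$ and $1$. As $b\neq0$, the function $\rho_2$ has a zero or a pole at one of them, which we call $y$. Note that $y\neq c_0$.

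Let $\cP\coloneqq\{f^j(0)\colon j\geq1\}$. We claim that there is $y'\notin\cP$ with $f^2(y')=y$ and $\mult_{y'}(f^2)=1$. The point $y$ has $d$ distinct non-zero preimages. If one of them lies outside $\cP$, any preimage of it will do.

Suppose instead that they all lie in $\cP$. No point has three preimages in $\cP$, and at most one point has two. So $d=2$ and $y$ is that point. If a preimage of $y$ differs from both $c_0$ and $y$, then it has a non-zero preimage outside $\cP$, and the claim holds. Otherwise the preimages of $y$ are $c_0$ and $y$. Then $f(c_0)=y=-c_0$, so $c_0$ is special. This proves the claim.

Now $\rho_4$ has a zero or a pole at $y'$, and $f^{l-4}$ is unramified above $y'$. Hence $\rho_l$ has at least $d^{l-4}$ zeros or at least $d^{l-4}$ poles.
\end{proof}

The next lemma is a descent of the kind familiar from Mahler's method \cite{nishioka}. Fix $\nu\geq1$ and $\beta_1,\ldots,\beta_\nu\in\{0,1,z^d\}$, and put
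$$\Pi(z,X,T_1,\ldots,T_\nu)\coloneqq\big(f(z),X,f'(z)T_1+\beta_1,\ldots,f'(z)T_\nu+\beta_\nu\big).$$
Let $\gamma_j=(z,f^j,\ldots)\in k(z)^{\nu+2}$, for $j\geq0$, be tuples with $\Pi(\gamma_j)=\gamma_{j-1}\circ f$ for $j\geq1$. Write $\gamma_j^-$ for $\gamma_j$ without its last entry. By \eqref{chain}, the entries $1/\lambda_j$, $-A_j/\lambda_j$ and $-B_j/\lambda_j$ are allowed, with $\beta=0$, $1$ and $z^d$ respectively.

\begin{lemma}\label{lem:descent}
Let $1\leq l\leq m$ and $e\geq 1$. Suppose that $\gamma_m$ has a relation of degree at most $e$, and that for $m-l<j\leq m$ the tuple $\gamma_j^-$ has no relation of degree at most $4e^2$. Then $\gamma_m$ has an irreducible relation $P$ of degree at most $e$, involving $T_\nu$, such that
$$\widetilde P\circ\Pi^l=uP$$
for some polynomial $\widetilde P$ over $k$ and some non-zero $u\in k[z]$.
\end{lemma}
\begin{proof}
Call a polynomial \emph{small} if it has degree at most $e$ in $X$ and total degree at most $e$ in $(z,T)=(z,T_1,\ldots,T_\nu)$. Let $P=P_m$ be an irreducible relation for $\gamma_m$ of degree at most $e$. Given a small irreducible relation $P_j$ for $\gamma_j$, with $j>m-l$, we construct a small irreducible relation $P_{j-1}$ for $\gamma_{j-1}$ such that $P_{j-1}\circ\Pi=z^bP_j$ for some $b\geq0$. We can then take $\widetilde P=P_{m-l}$.

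By hypothesis $P_j$ involves $T_\nu$. Let $\zeta$ be a primitive $d$-th root of unity, and put $\iota(z,X,T)\coloneqq(\zeta z,X,\zeta T)$. Then $\gamma_j(\zeta z)=\iota(\gamma_j(z))$, so $P_j\circ\iota$ is also an irreducible relation for $\gamma_j$. It is proportional to $P_j$, since otherwise their resultant in $T_\nu$ would be a relation for $\gamma_j^-$ of degree at most $4e^2$. So, if $e_0\leq e$ is the degree of $P_j$ in $(z,T)$, then $P_j$ is a $k[X]$-linear combination of monomials $z^{e_0-di-|\alpha|}T^\alpha$, where $i\geq0$ and $|\alpha|=\sum_h\alpha_h$.

Write $\beta_h=\widetilde\beta_h\circ f$ with $\widetilde\beta_h\in\{0,1,z-c_0\}$, and replace each such monomial by
$$(z-c_0)^{e_0-i-|\alpha|}\prod_h\big((T_h-\widetilde\beta_h)/d\big)^{\alpha_h}.$$
The resulting polynomial is small, and its composition with $\Pi$ is $z^{(d-1)e_0}P_j$. Divide it by the largest possible power of $z-c_0$, and call the quotient $P_{j-1}$. Then $P_{j-1}\circ\Pi=z^bP_j$ with $b\geq 0$, so $P_{j-1}$ is a relation for $\gamma_{j-1}$.

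In any factorization of $P_{j-1}$ into two factors, one factor $R$ has $R\circ\Pi$ equal to a constant times a power of $z$. Then $R$ is a constant times a power of $z-c_0$, and hence constant. So $P_{j-1}$ is irreducible.
\end{proof}

\begin{proposition}\label{prop:nonspecial}
Suppose that $c_0$ is not special. If $(z,f^m,1/\lambda_m,-B_m/\lambda_m)$ has a relation of degree at most $e$, then $d^m\ll e^7$.
\end{proposition}
\begin{proof}
\textbf{Step 1: a relation of degree at most $e$ for $(z,f^m,1/\lambda_m)$ forces $d^m\ll e^3$.} Let $l$ be minimal with $d^{l-4}>e$, and suppose that $d^{m-l}>4e^2$. The pair $(z,f^j)$ has no relation of degree less than $d^j$, so Lemma \ref{lem:descent} gives
$$\widetilde P(f^l,X,\lambda_lT)=uP(z,X,T).$$
Write $P=\sum_{i=0}^ba_iT^i$ and $\widetilde P=\sum_{i=0}^b\widetilde a_iT^i$, with $b\geq1$ and $a_b\neq0$. We have $a_0\neq0$, because $P$ is irreducible and $T$ is not a relation. The element
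$$a_b/a_0=\big((\widetilde a_b/\widetilde a_0)\circ f^l\big)\lambda_l^b$$
of $\kappa(z)$ has degree at most $e$, which contradicts Lemma \ref{lem:differential}. Hence $d^m\leq4e^2d^l\ll e^3$.

\textbf{Step 2: reduction to a single rational function.} Now take a relation as in the statement, and let $l$ be minimal with $d^{l-4}>2e$. Suppose that $d^{m-l}\geq Ce^6$, with $C$ large in terms of $d$. We will reach a contradiction, which proves the proposition. By Step 1, Lemma \ref{lem:descent} applies and gives
$$\widetilde P(f^l,X,\lambda_lT,\lambda_lY+B_l)=uP(z,X,T,Y).$$
Choose a power of $T$ whose coefficient in $P$ has degree $b\geq1$ in $Y$. Compare the coefficients of this power on the two sides, and make them monic in $Y$. This gives
\begin{equation}\label{monic}
\sum_{i=0}^b(\widetilde a_i\circ f^l)(\lambda_lY+B_l)^{b-i}=\lambda_l^b\sum_{i=0}^ba_iY^{b-i},
\end{equation}
where now $a_i,\widetilde a_i\in\kappa(z)$, $a_0=\widetilde a_0=1$, and each $a_i$ has degree at most $e$.

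Let $q$ be the largest power of $p$ dividing $b$, with $q=1$ if $p=0$. In $k$ we have $\binom bi=0$ for $0<i<q$, and $\binom bq\neq0$. We claim that $\widetilde a_i=0$ for $0<i<q$. Indeed, for the least $i$ violating this, \eqref{monic} would give $a_i=(\widetilde a_i\circ f^l)\lambda_l^{-i}$, contradicting Lemma \ref{lem:differential}. Comparing the coefficients of $Y^{b-q}$, we find that $\rho\coloneqq-\widetilde a_q/\binom bq$ satisfies
\begin{equation}\label{theta}
\deg\frac{\rho\circ f^l-B_l^q}{\lambda_l^q}\leq e.
\end{equation}
If $q>1$, the derivative of this function is $(\rho'\circ f^l)\lambda_l^{1-q}$, and it has degree at most $2e$. By Lemma \ref{lem:differential} we get $\rho'=0$, so $\rho$ is a $p$-th power in $\kappa(z)$. Taking $p$-th roots repeatedly, we may assume that \eqref{theta} holds with $q=1$.

\textbf{Step 3: the case $q=1$.} Put $\theta_0\coloneqq\rho$ and $\theta_{j+1}\coloneqq(\theta_j\circ f-z^d)/f'$. By \eqref{chain}, $\theta_l$ is the function in \eqref{theta}. Let $\pi(\theta)$ be the number of poles of $\theta$ on $\mathbb P^1$, counted with multiplicity, where the order of a pole at $\infty$ is lowered by one. The recursion gives $\pi(\theta_{j+1})\geq d\,\pi(\theta_j)$. Since $\pi(\theta_l)\leq e<d^{l-3}$, the functions $\theta_0,\ldots,\theta_3$ are polynomials of degree at most one.

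The identity $\theta_j(z^d+c_0)=z^{d-1}(d\theta_{j+1}+z)$ then shows, for $j=0,1,2$, that
$$\theta_j=\alpha_j(z-c_0)\quad\text{and}\quad\theta_{j+1}=(\alpha_j-1)z/d$$
for some $\alpha_j\in\kappa$. Thus $\theta_1$ and $\theta_2$ vanish both at $0$ and at $c_0\neq0$, so they are zero. But $\theta_1=0$ gives $\theta_2=-z/d$, a contradiction.
\end{proof}

Lemma \ref{lem:differential} fails at the special parameters. For these we use the derivative with respect to $c$ alone.

\begin{proposition}\label{prop:special}
Suppose that $c_0$ is special. If $(z,f^m,-A_m/\lambda_m)$ has a relation of degree at most $e$, then $d^m\ll e^3$.
\end{proposition}
\begin{proof}
Let $l$ be minimal with $d^{l-2}>8e$, and suppose by contradiction that $d^{m-l}>4e^2$. Lemma \ref{lem:descent} gives $\widetilde P(f^l,X,\lambda_lY+A_l)=uP(z,X,Y)$.

Put $\psi(t)=t$ if $c_0=0$, and $\psi(t)=t+t^{-1}$ otherwise. Put $\eta(t)\coloneqq t\psi'(t)$. Since $f(\psi(t))=\psi(t^d)$, we have
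$$\lambda_l(\psi(t))=\frac{d^l\eta(t^{d^l})}{\eta(t)},\qquad A_l(\psi(t))=d^l\eta(t^{d^l})S(t),\qquad\text{where } S(t)\coloneqq\sum_{j=1}^l\frac{d^{-j}}{\eta(t^{d^j})}.$$
Let $\omega$ be a primitive $d^l$-th root of unity, and let $y\in\overline{\kappa(t)}$ be a root of $P(\psi(t),X,Y)$. The points $\psi(t)$ and $\psi(\omega t)$ have the same image under $f^l$. So there is a root $y'$ of $P(\psi(\omega t),X,Y)$ such that
$$\lambda_l(\psi(t))y+A_l(\psi(t))=\lambda_l(\psi(\omega t))y'+A_l(\psi(\omega t)).$$
Equivalently,
$$S(\omega t)-S(t)=y/\eta(t)-y'/\eta(\omega t).$$
The absolute Weil heights of $y$ and $y'$ over $\kappa(t)$ are at most $2e$, and that of $\eta$ is at most $2$. Hence $S(\omega t)-S(t)$ has degree at most $4e+4\leq8e$.

If $c_0=0$, this function has a pole of order $d^{l-1}$ at $t=0$. In the other case $d=2$, and the form $S(t)\,dt/t$ has residue $-3/(2\cdot4^l)$ at the roots of unity of order $2^l$, and residue $-11/(2\cdot4^l)$ at those of order $2^{l-1}$. These residues differ because $p\neq2$, so $S(\omega t)-S(t)$ has a pole at each of the $2^{l-2}$ roots of unity of order $2^{l-1}$. In both cases the degree is at least $d^{l-2}>8e$, a contradiction.
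\end{proof}

\subsection{The proof of Theorem \ref{thm:sing}.}
From now on $c$ is again an indeterminate, and $\cA\coloneqq k[z,c]/I_n$.

\begin{lemma}\label{lem:invariant}
The ideal $I_n$ is stable under $P\mapsto P\circ f$.
\end{lemma}
\begin{proof}
Modulo $F_n$ we have $f^n\equiv z$. Hence $F_n\circ f\equiv0$ and $\lambda_n\circ f=\prod_{j=1}^nf'(f^j)\equiv\lambda_n$. Computing $B_{n+1}$ in two ways by \eqref{chain} gives
$$B_n\circ f+(\lambda_n\circ f)z^d=(f^n)^d+f'(f^n)B_n,$$
so $B_n\circ f\in I_n$. Likewise, $A_n\circ f+\lambda_n\circ f=1+f'(f^n)A_n$ shows that $A_n\circ f\in I_n$.
\end{proof}

Write $n=m+r$. By \eqref{chain}, $\lambda_m$ is a unit of $\cA$, and in $\cA$ we have
\begin{equation}\label{jets}
\Big(z,\ \frac1{\lambda_m},\ -\frac{A_m}{\lambda_m},\ -\frac{B_m}{\lambda_m}\Big)=\big(f^r(X),\lambda_r(X),A_r(X),B_r(X)\big)\quad\text{at }X=f^m.
\end{equation}

\begin{lemma}\label{lem:fibre}
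If $c_0$ is special, then $\dim\cA/(c-c_0)\cA\ll d^{4n/5}$.
\end{lemma}
\begin{proof}
We may assume that $n$ is large. Specialize $c$ to $c_0$. Put $r\coloneqq\lfloor2n/5\rfloor-C$ and $e\coloneqq\lceil(6d^r)^{1/2}\rceil$, where $C$ is an integer that is large in terms of $d$. Since $\binom{e+3}3>ed^r+1$, there is a non-zero $P\in k[z,X,Y]$ of degree at most $e$ with $P(f^r(X),X,A_r(X))=0$.

The polynomial $\lambda_m^eP(z,f^m,-A_m/\lambda_m)\in k[z]$ vanishes in $\cA/(c-c_0)\cA$ by \eqref{jets}. It is non-zero by Proposition \ref{prop:special} and the choice of $C$. Its degree is at most $2ed^m\ll d^{4n/5}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
Every root $x$ of $F_n$ has $\delta(\lambda_n(x)-1)=n(d-1)$. Hence
\begin{equation}\label{disc}
\tau_n\leq\deg_c\Res_z(F_n,\lambda_n-1)=n(d-1)d^{n-1},
\end{equation}
and we may assume that $n$ is large. Put $r\coloneqq\lfloor3n/10\rfloor-C$, $m\coloneqq n-r$ and $e\coloneqq\lceil(48d^r)^{1/3}\rceil$, where $C$ is an integer that is large in terms of $d$. Then $e\ll d^{n/10}$, and $d^m/e^7$ exceeds the constant of Proposition \ref{prop:nonspecial}.

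We look for a non-zero $P\in k[c][z,X,T,Y]$, of total degree at most $e$ in $(z,X,T,Y)$ and of degree at most $er$ in $c$, such that
$$P(f^r(X),X,\lambda_r(X),B_r(X))=0.$$
The left hand side has degree at most $ed^r$ in $X$ and weight at most $2der$. So its coordinates in the basis $M_i(X)$ have degree at most $2er$ in $c$. This gives at most $(2er+1)(ed^r+1)$ linear equations in $(er+1)\binom{e+4}4$ unknowns. As $\binom{e+4}4\geq2(ed^r+1)$, a solution exists. After dividing by the greatest common divisor of its coefficients, we may assume that $P$ is non-zero modulo $c-c_0$ for every $c_0\in k$.

Now put
$$P^*\coloneqq\lambda_m^eP(z,f^m,1/\lambda_m,-B_m/\lambda_m)\in k[z,c].$$
By \eqref{jets} we have $P^*\in I_n$. Moreover,
$$\deg P^*\leq2ed^m\ll d^{4n/5},\qquad w(P^*)\leq der+e+dem\ll nd^{n/10}.$$
By Proposition \ref{prop:nonspecial}, $P^*$ is non-zero modulo $c-c_0$ whenever $c_0$ is not special. Hence $P^*=qQ$, where $Q$ is primitive and $q\in k[c]$ is a non-zero polynomial all of whose roots are special. Note that $\delta(q)+w(Q)=w(P^*)$.

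The cyclic module $Q\cA$ is annihilated by $q$, so Lemma \ref{lem:fibre} gives
$$\dim Q\cA\leq\dim\cA/q\cA\ll d^{4n/5}\deg_cq\ll nd^{9n/10}.$$
If $Q$ is constant we are done. Otherwise, Lemma \ref{lem:invariant} allows us to apply Proposition \ref{prop:ideal}, and we get
\[\tau_n\ll n\cdot nd^{9n/10}+n\cdot d^{4n/5}\cdot nd^{n/10}\cdot n^2\ll n^4d^{9n/10}.\qedhere\]
\end{proof}

\section{Factoring dynatomic polynomials modulo primes}\label{sec:factor}

To pass from Theorem \ref{thm:sing} to Theorem \ref{thm:giant}, we show that two large complementary factors of $F_n$ must meet often.

\begin{lemma}\label{lem:cut}
Let $F_n=GH$, where $G,H\in k[c][z]$ are monic and $0<D\coloneqq\deg G<d^n$. Then $D(d^n-D)\leq d^n\tau_n$.
\end{lemma}
\begin{proof}
We first check that $I_n\subseteq(G,H)$. This is clear for $F_n$ and its two partial derivatives, so only $B_n$ needs an argument. The roots of $G$ lie in $s\,k[[s^{1-d}]]$. Hence the coefficient of $z^{D-i}$ in $G$ only involves powers $c^j$ with $j\equiv i\bmod d-1$. In other words, all monomials of $G$ have total degree congruent to $D$ modulo $d-1$. Similarly, those of $H$ have total degree congruent to $d^n-D\equiv1-D$.

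Let $G_u$ be obtained from $G$ by multiplying each monomial of degree $D+(d-1)i$ by $u^i$. Define $H_u$ in the same way, with $1-D$ in place of $D$. Then $G_u,H_u\in k[u^{\pm1}][z,c]$, and $G_uH_u+z$ is the $n$-th iterate of $uz^d+c$. Differentiating at $u=1$ gives $B_n\in(G,H)$. Therefore $\deg_c\Res_z(G,H)\leq\tau_n$.

If $x$ is a root of $G$ and $y$ is a root of $H$, then by Section \ref{sec:infinity}
$$\delta(x-y)=1-(d-1)\cdot\#\{1\leq j\leq n-1\colon x,y\text{ lie in the same disc of level }j\}.$$
A disc $\cD$ of level $j\leq n$ contains $d^{n-j}$ roots of $F_n$. Let $N_\cD$ of them be roots of $G$. By the Cauchy--Schwarz inequality, the number of pairs $(x,y)$ lying in a common disc of level $j$ is
$$\sum_\cD N_\cD(d^{n-j}-N_\cD)\leq d^{-j}D(d^n-D).$$
Consequently,
\[d\deg_c\Res_z(G,H)\geq D(d^n-D)\Big(1-(d-1)\sum_{j=1}^{n-1}d^{-j}\Big)=d^{1-n}D(d^n-D).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:giant}]
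By Theorem \ref{thm:sing}, there is $n_0\geq2$, depending only on $d$, such that $\tau_n<2d^n/9$ for $n\geq n_0$. For such $n$, Lemma \ref{lem:cut} shows that $F_n$ has no factor with degree in $[d^n/3,2d^n/3]$. If all its irreducible factors had degree less than $d^n/3$, a product of some of them would have degree in this interval. So $F_n$ has a monic irreducible factor $\Psi_n$ of degree greater than $2d^n/3$.

Lemma \ref{lem:cut}, applied to $G=\Psi_n$, gives $d^n-\deg\Psi_n\leq3\tau_n/2$. Finally, $\Psi_n$ divides $\Phi_n$, because $\deg\Phi_m\leq d^{n/2}\leq d^n/2$ for every proper divisor $m$ of $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:genus}]
Let $\cO\coloneqq k[z,c]/(F_n)$, and let $\widetilde\cO$ be its normalization. The conductor of a reduced plane curve contains the partial derivatives of its equation, and its codimension in $\cO$ equals $\dim\widetilde\cO/\cO$ (see \cite[Chapter IV]{serre}). So \eqref{euler} gives $\dim\widetilde\cO/\cO\leq\tau_n$. By \eqref{disc}, the discriminant of $\widetilde\cO$ over $k[c]$ has degree $n(d-1)d^{n-1}+O(\tau_n)$.

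Put $H\coloneqq F_n/\Psi_n$. The components of $H=0$ contribute at most $\deg_c\Res_z(H,\lambda_n-1)\leq n\deg H\ll n\tau_n$ to this degree. The roots of $\Psi_n$ lie in $k((1/s))$ and have $\delta=1$, so all points above $c=\infty$ are tamely ramified, with index $d$. By the Hurwitz formula, the canonical divisor on the smooth projective model of $\Psi_n=0$ has degree
$$-2d^n+(d-1)d^{n-1}+n(d-1)d^{n-1}+O(n\tau_n).$$
Theorem \ref{thm:sing} now gives the formula. It applies in particular to $k=\mathbb C$, where $\Psi_n=\Phi_n$.
\end{proof}

\section{Theorem \ref{thm:giant} in towers: preperiodic points}\label{sec:preper}

We will use the $abc$ inequality for rational functions \cite{mason}: if $\varphi\in k(a)$ has non-zero derivative, then $\varphi^{-1}(\{0,1,\infty\})\subseteq\mathbb P^1(k)$ has at least $\deg\varphi+2$ points. As in the treatment of critical orbits by Ferraguti and Micheli \cite{FM}, uniformity in $p$ comes from controlling the inseparability of the function to which the inequality is applied.

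Put $c_j\coloneqq f^j(0)\in k[c]$ for $j\geq1$. This polynomial has degree $d^{j-1}$. In the proof below, degrees and derivatives of elements of $k[c]$ are taken with respect to $c$.

\begin{proof}[Proof of Theorem \ref{thm:preper}]
Put $\Theta_m\coloneqq\Psi_n(\zeta f^m(z),c)$. Its leading coefficient is constant, so it suffices to prove irreducibility over $k(c)$. The polynomial $\Theta_0$ is irreducible. Suppose that $m\geq1$ is minimal such that $\Theta_m=\Theta_{m-1}\circ f$ is reducible, and let $y$ be a root of $\Theta_{m-1}$.

By Capelli's lemma, $z^d-(y-c)$ is reducible over $k(c,y)$. By Kummer theory, $y-c$ is then an $\ell$-th power in this field, for some prime $\ell\mid d$. Taking norms, we find that $\Psi_n(\zeta c_m,c)=W^\ell$ for some $W\in k[c]$. Put $H\coloneqq F_n/\Psi_n$. Evaluating $F_n$ at $\zeta c_m$ gives
\begin{equation}\label{power}
X^d+\gamma=SW^\ell,\qquad\text{where } X\coloneqq c_{n+m-1},\quad\gamma\coloneqq c-\zeta c_m,\quad S\coloneqq H(\zeta c_m,c).
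\end{equation}
Let $N\coloneqq d^{n+m-1}$. Then $\deg X=N/d$, $\deg\gamma=d^{m-1}$ and $\deg S=d^{m-1}\deg_zH$. By Theorem \ref{thm:giant}, the last two degrees are $o(N)$ as $n\to\infty$, uniformly in $m$ and $k$. We show that \eqref{power} is impossible for large $n$.

\textbf{Case 1: $d\geq3$.} Put $a\coloneqq c^{d-1}$. Each $c_j$ lies in $c(1+ak[a])$. So we can write $X=cX_1$ and $\gamma=c\gamma_1$, where $X_1,\gamma_1\in k[a]$ do not vanish at $a=0$. The function
$$\varphi\coloneqq-X^d/\gamma=-aX_1^d/\gamma_1\in k(a)$$
has a simple zero at $a=0$, so its derivative with respect to $a$ is non-zero. Its degree in $a$ is at least $(N-\deg\gamma)/(d-1)$. It has at most $N/(d(d-1))+o(N)$ distinct zeros and poles.

The points where $\varphi=1$ are roots of $U\coloneqq aX_1^d+\gamma_1$, and $cU(c^{d-1})=SW^\ell$. Let $a_0$ be a root of $U$ whose multiplicity is prime to $\ell$. Then $a_0\neq0$, and the ramification indices of $c\mapsto c^{d-1}$ are also prime to $\ell$. So $S$ vanishes at the points above $a_0$. Hence $U$ has at most $N/(\ell(d-1))+\deg S$ distinct roots.

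The $abc$ inequality now gives $N\leq N/d+N/\ell+o(N)$. This fails for large $n$, since $1/d+1/\ell\leq5/6$.

\textbf{Case 2: $d=2$.} Here $\ell=2$ and $\gamma=c+c_m\equiv2c\bmod c^2$. Put $E\coloneqq2X'\gamma-X\gamma'$. We have
$$XE=(SW^2)'\gamma-SW^2\gamma',$$
so $W$ divides $XE$. It therefore divides $\gamma E=SW^2E-X^2E$. Write $\gamma E=WZ$. Since $\deg W=N/2-o(N)$, we have $\deg Z\leq o(N)$, and
\begin{equation}\label{ode}
S\gamma^2E^2=Z^2(X^2+\gamma).
\end{equation}

Let $Y\coloneqq c_{n+m-2}$, which has degree $N/4$. Then $X=Y^2+c$, so
$$E\equiv E_0+4\gamma YY'\bmod Y^2,\qquad\text{where }E_0\coloneqq2\gamma-c\gamma'\equiv2c\bmod c^2.$$
Reducing \eqref{ode} modulo $Y$ gives $S\gamma^2E_0^2\equiv Z^2(c^2+\gamma)$. For large $n$ this is an equality, since both sides have degree $o(N)$. Reducing \eqref{ode} modulo $Y^2$ then shows that $Y$ divides $RY'$, where $R\coloneqq8S\gamma^3E_0\neq0$. Thus $RY'=R_1Y$, where $R$ and $R_1$ have degree at most $o(N)$.

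For $i=1,2$ we have $Y\equiv c_i\bmod c_{n+m-2-i}^2$. Hence $Y\equiv c_i$ and $Y'\equiv c_i'$ modulo $c_{n+m-2-i}$, which has degree at least $N/16$. Comparing degrees once more, we get $Rc_i'=R_1c_i$ for both values of $i$. So $c_1'/c_1=c_2'/c_2$, that is, $1/c=(2c+1)/(c^2+c)$. This is false in every characteristic.
\end{proof}

\end{document}
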